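\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The exact order in the Erd\H{o}s--Fuchs problem]{The exact order in the Erd\H{o}s--Fuchs problem for $k$-fold sums and power main terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\ge2$, $0<\beta<k$ and $c>0$. We show that some $A\subseteq\N$ satisfies
\[
 R_{k,A}(N)=cN^\beta+O(N^\theta),\qquad
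 \theta=\frac{(k-1)\beta}{k}\max\Bigl(\frac12,1-\frac\beta k\Bigr),
\]
where $R_{k,A}(N)=\#\{(a_1,\dots,a_k)\in A^k:a_1+\dots+a_k\le N\}$, and that no set has error $o(N^\theta)$. Moreover, one set can attain the optimal order for any finite range of $k$ and for the corresponding Ces\`aro sums. This sharpens results of Yang--Zhao and of Dai--Pan.
\end{abstract}

\maketitle

\section{Introduction}

For $A\subseteq\N:=\{0,1,2,\ldots\}$ and integers $k\ge2$, $N\ge0$, put
\[
 R_{k,A}(N)=\#\{(a_1,\dots,a_k)\in A^k:a_1+\dots+a_k\le N\}.
\]

The theorem of Erd\H{o}s and Fuchs \cite{EF}, as refined by Jurkat (unpublished) and Montgomery--Vaughan \cite{MV}, rules out $R_{2,A}(N)=cN+o(N^{1/4})$ for $c>0$. Conversely, Ruzsa \cite{Ruzsa} constructed a set with error $O(N^{1/4}\log N)$, and Yang and Zhao \cite{YZ} recently found one with
\begin{equation}\label{eq:YZ}
 R_{2,A}(N)=\frac\pi4N+O\bigl(N^{1/4}\sqrt{\log N}\bigr).
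\end{equation}

The general problem has $k$ summands and main term $cN^\beta$ with $0<\beta<k$. Write
\begin{equation}\label{eq:theta}
 \alpha=\frac\beta k,\qquad
 \theta=\theta(k,\alpha)=(k-1)\alpha\max\Bigl(\frac12,1-\alpha\Bigr).
\end{equation}
Dai and Pan \cite{DP} obtained, for a particular $c$, a sequence with error
\begin{equation}\label{eq:DP}
 O\bigl(N^{\theta+(k-2)\alpha\min(\alpha,1/2)}\sqrt{\log N}\bigr),
\end{equation}
where $\sqrt{\log N}$ becomes $\log N$ if $\beta=k/2$. For $\beta=1$ and $k\ge3$, Guo and Yan \cite{GY} reduced this to $O(N^\theta)$, and Yan \cite{Yan} showed that $o(N^\theta)$ is then impossible. We determine the optimal order in the whole range.

\begin{theorem}\label{thm:main}
Let $k\ge2$, $0<\beta<k$ and $c>0$, and let $\theta$ be given by \eqref{eq:theta}. There is a set $A\subseteq\N$ such that
\[
 R_{k,A}(N)=cN^\beta+O(N^\theta)
\]
for all integers $N\ge1$. No set $A\subseteq\N$ satisfies $R_{k,A}(N)=cN^\beta+o(N^\theta)$.
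\end{theorem}

Thus the logarithms in \eqref{eq:YZ} and \eqref{eq:DP} are removed, and \eqref{eq:DP} is improved by a power of $N$ whenever $k\ge3$. For $k=4$ and $\beta=2$, for instance, $N^{5/4}\log N$ is replaced by $N^{3/4}$.

The optimal order can also be attained in many of these problems at once. For real $\tau\ge1$, define the Ces\`aro sums $R^\tau_{k,A}$ by
\[
 \sum_{N\ge0}R^\tau_{k,A}(N)z^N=(1-z)^{-\tau}\Bigl(\sum_{a\in A}z^a\Bigr)^k,
\]
so that $R^1_{k,A}=R_{k,A}$.

\begin{theorem}\label{thm:sim}
Let $0<\alpha<1$, $\kappa>0$ and $K\ge2$. There is a set $A\subseteq\N$ such that
\[
 R^\tau_{k,A}(N)=\kappa^k\binom{N+k\alpha+\tau-1}{N}
 +O\bigl(N^{\theta(k,\alpha)+(\tau-1)(1-\alpha)}\bigr)
\]
for every integer $2\le k\le K$ and every real $1\le\tau\le K$. No set satisfies this with $o$ in place of $O$, even for one pair $(k,\tau)$.
\end{theorem}

With $\alpha=1/2$ and $\kappa=\sqrt\pi/2$, which is the setting of \eqref{eq:YZ}, we obtain a single set for which
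\begin{gather*}
 R_{2,A}(N)=\frac\pi4N+O(N^{1/4}),\qquad
 R_{3,A}(N)=\frac\pi6N^{3/2}+O(N^{1/2}),\\
 R_{4,A}(N)=\frac{\pi^2}{32}(N^2+3N)+O(N^{3/4}),
\end{gather*}
and all three error terms are of the smallest possible order.

We obtain $A$ by gradually rounding a smooth density. The local changes have many vanishing moments, which extends the pairing used in \cite{YZ}. To avoid the logarithms that independent choices produce, we use the partial colouring method of Beck \cite{Beck} and Spencer \cite{Spencer}, in the random walk form of Lovett and Meka \cite{LM}. That method deals with linear constraints. Ours have degree up to $k$, so they drift under the walk. The main new step is to cancel the drift of all convolution powers together, by means of auxiliary noise placed near a Cantor set where the density is not yet rounded (see Lemma \ref{lem:key}). The final rounding is a form of sigma-delta quantization \cite{DD}.

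The lower bounds are the easier half. For $\beta\ge k/2$ the one in Theorem \ref{thm:main} goes back, up to at most a power of $\log N$, to Vaughan \cite{Vaughan}; see also Hayashi \cite{Hayashi}. Our proof adapts Yan's argument for $\beta=1$. We do not determine the best implied constants, and we do not treat the endpoint $\beta=k$.

\section{Preliminaries}

A real sequence $F=(F(x))_{x\in\Z}$ is identified with $\sum_xF(x)z^x$, so \emph{products and powers of sequences are convolutions}. Sequences on $\N$ are extended by zero. We write $I=(1-z)^{-1}$ for the summation operator, $F(J)=\sum_{x\in J}F(x)$, and $\widehat F(\xi)=\sum_xF(x)e^{2\pi ix\xi}$. Norms of $\widehat F$ are taken on $\mathbb R/\Z$. A dyadic interval has the form $[at,(a+1)t)$, where $a\in\Z$ and $t$ is a power of two.

Fix $0<\alpha<1$, a power of two $r\ge2$, and a real sequence $w$ on $\N$ with
\begin{equation}\label{eq:w}
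 w(x)\asymp x^{\alpha-1},\qquad w(x+1)-w(x)\ll x^{\alpha-2}
\end{equation}
and $w(x)>0$ for large $x$. Put
\[
 h(x)=x^{1-\alpha},\qquad e(j,\tau)=\frac{(j-1)\alpha}2+(\tau-1)(1-\alpha).
\]
The upper bounds in both theorems come from the following statement, which is proved in Section \ref{sec:proof}.

\begin{proposition}\label{prop:round}
There is a set $A\subseteq\N$ such that
\[
 \bigl(I^\tau(\ind_A-w)^j\bigr)(x)\ll(x+1)^{e(j,\tau)}\qquad(x\in\N)
\]
for every integer $1\le j\le r$ and every real $1\le\tau\le r$.
\end{proposition}

We need the Azuma--Hoeffding inequality \cite{Azuma} in its standard maximal form.

\begin{lemma}\label{lem:azuma}
Let $Y_1,\dots,Y_T$ be martingale differences, and let $c_i$ be determined by the past at time $i$. Suppose that $|Y_i|\le c_i$, or that, given the past, $Y_i$ is a linear form in independent uniform signs with variance at most $c_i^2$. Then, for $t,V>0$,
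\[
 \Prob\Bigl(\max_l\Bigl|\sum_{i\le l}Y_i\Bigr|\ge t,\ \sum_ic_i^2\le V\Bigr)\le2\exp(-t^2/2V).
\]
\end{lemma}

We also use three classical facts, for $2\le p<\infty$. Khintchine's inequality gives $\E|Y|^p\ll_p(\E|Y|^2)^{p/2}$ for a linear form $Y$ in independent uniform signs. Burkholder's inequality \cite{Burk} gives
\[
 \E\max_l\Bigl|\sum_{i\le l}Y_i\Bigr|^p\ll_pT^{p/2-1}\sum_{i\le T}\E|Y_i|^p
\]
for martingale differences. By the theorem of M.~Riesz \cite[Chapter VII]{Zyg}, restricting $F$ to an interval increases $\|\widehat F\|_p$ by at most a factor $O_p(1)$.

Call a finitely supported sequence $u$ \emph{balanced} if it is divisible by $(1-z)^r$. Equivalently, $\langle u,q\rangle:=\sum_xu(x)q(x)=0$ for all polynomials $q$ of degree less than $r$. If a balanced $u$ is supported in an interval of length $t$, then so is $I^\tau u$, and
\begin{equation}\label{eq:bal}
 \|I^\tau u\|_\infty\ll\|u\|_1t^{\tau-1}\qquad(\tau=1,\dots,r).
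\end{equation}

For a power of two $M$, \emph{block $M$} is the interval $[M,2M)$, and $H_M$ is the largest power of two not exceeding $h(M)$. We first replace $w$ by a step function.

\begin{lemma}\label{lem:start}
Let $M_0$ be a large power of two. There is a sequence $w_0\ge0$ that vanishes below $M_0$, is constant on the dyadic intervals of length $H_M$ in each block $M$, and satisfies $w_0(x)\asymp x^{\alpha-1}$ for $x\ge M_0$ with constants independent of $M_0$. Moreover, $\nu_0=w_0-w$ satisfies
\[
 \sum_{y\le x}|\nu_0(y)|\ll_{M_0}\log(x+2),\qquad
 I^\tau\nu_0(x)\ll_{M_0}(x+1)^{e(1,\tau)}\quad(\tau=1,\dots,r).
\]
\end{lemma}

\begin{proof}
Take $r$ consecutive intervals of length $t$. Within distance $O(t)$ of them, a polynomial of degree less than $r$ is bounded by a constant times the largest modulus of its $r$ averages. Indeed, after rescaling by $t$, averaging is a unipotent map with bounded coefficients, followed by evaluation at $r$ consecutive integers. By duality, for any $F$ supported within distance $O(t)$ of the intervals there is a step function $F^*$ on them such that $F-F^*$ is balanced and $\|F^*\|_\infty\ll\|F\|_1/t$.

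Divide each block $M\ge M_0$ into runs of $r$ intervals of length $H_M$, and replace $w$ by $w^*$ on each run. By \eqref{eq:w}, $w$ is within $O(1/M)$ of a constant on a run, so $w^*-w\ll1/M$. Next replace $F=w|_{[0,M_0)}$ by $F^*$, formed with the $r$ equal parts of a block $M_1$. Then $F^*\ll_{M_0}1/M_1$, which is negligible compared with $M_1^{\alpha-1}$ when $M_1$ is large. The assertions now follow from \eqref{eq:bal}.
\end{proof}

The next lemma produces well spread noise with a nearly prescribed convolution square.

\begin{lemma}\label{lem:shift}
Let $(v',v'')$ be a random pair of finitely supported sequences, taking finitely many values, with \emph{spectrum} $S=\E(|\widehat{v'}|^2+|\widehat{v''}|^2)$. Put
\[
 b=\pm2^{-1/2}(z^lv'+z^{-l}v''),
\]
where the sign and $l\in\{0,\dots,P-1\}$ are uniform and independent of each other and of the pair. Then $\E b=0$, $\E|\widehat b|^2\le S$, and
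\begin{equation}\label{eq:toep}
 \E\langle b,g\rangle^2\le\frac1P\int_0^1S|\widehat g|^2
\end{equation}
for every finitely supported $g$. Moreover, $\E b^2=\E v'v''+E$, where
\[
 \|(1-z^2)E\|_2\le\|S\|_2/P.
\]
\end{lemma}

\begin{proof}
The first two assertions are clear. For \eqref{eq:toep}, use
$\langle b,g\rangle^2\le\langle z^lv',g\rangle^2+\langle z^{-l}v'',g\rangle^2$, extend the sum over $l$ to $\Z$, and apply Parseval's identity. Finally,
\[
 E=\frac1{2P}\sum_{0\le l<P}\bigl(z^{2l}\,\E(v')^2+z^{-2l}\,\E(v'')^2\bigr).
\]
After multiplication by $1-z^2$ both sums telescope, and the Fourier transform of the result has modulus at most $S/P$.
\end{proof}

\section{Local moves}\label{sec:local}

We choose constants in the following order. First come a large integer $L$, the exponent $p=4r/\alpha$, a large number $B$, and
\[
 \eta=\frac{\alpha(1-\alpha)}{60pB}.
\]
Then come an integer $s_0$, numbers $K_2,\dots,K_r$, and the power of two $M_0$, each sufficiently large in terms of its predecessors. We work up to an arbitrarily large power of two $M_*$. In Sections \ref{sec:local} and \ref{sec:walk}, $\tau$ is an integer in $[1,r]$. Implied constants there do not depend on $K_j$, $M_0$ or $M_*$, and any dependence on $s_0$ is displayed.

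We start with $\mu=w_0$, modify $\mu$ repeatedly, and write $\nu=\mu-w_0$. The modifications are \emph{cuts} and \emph{refinements}, defined below, and small \emph{corrections}, defined in Section \ref{sec:walk}. Let $f$ be $w_0$ plus all cuts and corrections made so far. We shall always have
\begin{equation}\label{eq:f}
 |f-w_0|\le\frac{w_0}2,\qquad|I(f-w_0)|\le\frac1{10},\qquad
 I^\tau(f-w_0)(x)\ll h(x)^{\tau-1}.
\end{equation}

For an integer $l\ge1$, let $x_l$ be the least integer with $w_0([0,x_l))\ge l$, and put $x_0=M_0$. A \emph{cut} at level $l$ creates a \emph{cut point} $y$ with $f([0,y))=l$. The cut point of level $0$ is $M_0$.

To make a cut, fix a power of two $d\ll2^{-s_0}h(x_l)$, called its mesh, and take the multiple $y$ of $d$ with $f([0,y))\le l<f([0,y+d))$. Put
\[
 u=t^{-1}(1-z^t)^r\ind_{[y-t,y)}.
\]
Here $t\asymp h(x_l)$ is a power of two, so small that $|Iw_0-l|<1/3$ on the support of $u$. Thus different cuts have disjoint supports. We have $u([0,y))=1$ and $u([0,y+d))\ge1/2$. Hence there are $a^-\le0\le a^+$, both $O(2^{-s_0})$, such that adding $a^+u$ makes $y$ a cut point and adding $a^-u$ makes $y+d$ one. The cut consists in adding one of these two sequences to $\mu$. As $s_0$ is large, all cuts together use at most half of the room in the first two bounds of \eqref{eq:f}, and they respect the third.

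An \emph{atom} is the restriction of $\mu$ to the interval between the cut points of two consecutive levels; it has mass $1$. For $i\ge0$, the atoms between the levels $2Li$ and $2L(i+1)$ form a \emph{cell} with \emph{position} $x_{2Li}$. A cell consists of two \emph{groups} of $L$ consecutive atoms, and it belongs to the block containing its position. It is \emph{open} once all its $2L+1$ cut points exist. After that, $f$ will not change on it and its cut points remain cut points.

In an open cell, let $f_J$ be the restriction of $f$ to an interval $J$, normalized to have mass $1$. An atom has \emph{depth} $\ell$, \emph{carrier} $J$ and \emph{weight} $\lambda$ if it equals
\[
 \lambda f_{J'}+(1-\lambda)f_{J''},
\]
where $J$ arises from the atom's original interval by $\ell$ bisections, and $J',J''$ are the halves of $J$. The atom is \emph{fresh} if it equals $f_J$. By \eqref{eq:f}, a fresh atom has $3c_0\le\lambda\le1-3c_0$, where $c_0>0$ is independent of $L$. All atoms of a group will have the same depth, and all bisections will fall at integers.

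\begin{lemma}\label{lem:local}
Let $G_1,G_2$ be adjacent groups, in either order, whose depths differ by at most $1$. Suppose that the weights in $G_2$ lie in $[c_0,1-c_0]$. Write each atom of $G_1$ as a convex combination of finitely many probability measures on its carrier, called states. Then there is a random balanced $u$ with $\E u=0$ such that adding $u$ replaces each atom of $G_1$ by one of its states and changes each weight in $G_2$ by at most $c_0$. The chosen states determine $u$.
\end{lemma}

\begin{proof}
In this proof the implied constants are independent of $L$. All carriers have length $\asymp t$ for some $t$. For a polynomial $q$ of degree less than $r$, let $\|q'\|$ be the maximum of $|q'|$ on the real interval spanned by the two groups.

Consider the polytope of all convex combinations of states, one for each atom of $G_1$, that give $G_1$ its present moments of order less than $r$. It is defined by $L+r$ equations in nonnegative variables, so at a vertex all but at most $r$ atoms are in a single state. Write the present point as the mean of a random vertex, and then draw the states of the remaining atoms according to their coefficients. The resulting change $u'$ satisfies
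\[
 \E u'=0,\qquad\langle u',q\rangle\ll t\|q'\|.
\]

For the $l$th atom of $G_2$ put $g_l=f_{J''}-f_{J'}$. By the mean value theorem, $\langle g_l,q\rangle=t_lq'(\xi_l)$, where $t_l\asymp t$ and $\xi_l$ lies in the convex hull of the carrier. The degree of $q$ is bounded, so $|q'|\gg\|q'\|$ on a subinterval that occupies a fixed proportion of the span of $G_2$. For large $L$ this gives $\sum_l|\langle g_l,q\rangle|\gg Lt\|q'\|$. By duality there are numbers $\lambda_l\ll1/L$, depending only on the chosen states, such that $u'+\sum_l\lambda_lg_l$ is balanced. Its expectation is balanced too, so we may take $u=u'+\sum_l(\lambda_l-\E\lambda_l)g_l$.
\end{proof}

A cell has depth $\ell$ if all its atoms have depth $\ell$, its second group is fresh, and all its weights lie in $[2c_0,1-2c_0]$. A newly opened cell has depth $0$. To \emph{refine} a cell, apply Lemma \ref{lem:local} to its two groups with the states $f_{J'},f_{J''}$, and then once more with the groups exchanged. This writes a cell of depth $\ell$ as a convex combination of at most $4^L$ cells of depth $\ell+1$, each differing from it by a balanced sequence. Thus $\mu\ge0$, and on each open cell $\mu-f$ is balanced with $\ell^1$ norm at most $4L$. By \eqref{eq:bal} and \eqref{eq:f},
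\begin{equation}\label{eq:linear}
 I^\tau\nu(x)\ll h(x)^{\tau-1}.
\end{equation}

We split a refinement into at most $4^L$ binary choices: the first outcome against the conditional mean of the others, and so on. Every such choice, and every cut, is a \emph{move} in the following sense. We are given a balanced $u$ and an interval $[a^-,a^+]\ni0$ of length at most $1$, and we must add either $a^-u$ or $a^+u$ to $\mu$. In block $M$, the support of $u$ is covered by $O(1)$ disjoint intervals $J$, within $O(h(M))$ of the cell, such that
\begin{equation}\label{eq:move}
 |J|\asymp\rho h(M),\qquad u(J)=0,\qquad\|u\|_\infty\ll1/|J|,\qquad\mu(J)\gg1.
\end{equation}
The \emph{width} $\rho$ is $1$ for a cut and $2^{-\ell}$ for a refinement from depth $\ell$.

We now fix the order of the moves. Let $\cC_M$ be the middle-thirds Cantor set built on $[M,2M]$. We shall use the well-known identity
\begin{equation}\label{eq:cantor}
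 \cC_M+\cC_M=[2M,4M].
\end{equation}
The \emph{stages} are $s=s_0,2s_0,4s_0,\dots$, in this order. Stage $s$ treats, one after another, the blocks with $2M_0\le M\le M_*$ and $2^s\le M^\eta$. In such a block we open every cell whose position is at distance more than $2^{-s}M$ from $\cC_M$, making the missing cuts with mesh $2^{-2s}H_M$. We then refine all open cells of the block to depth $s$.

\begin{lemma}\label{lem:rounds}
Put $n=M^\alpha$ and $\sigma=2^{-3s-3}H_M$. The work of stage $s$ in block $M$ splits into $O(s)$ \emph{rounds}. A round consists of $m\ll n$ moves of a common width $\rho$, at most one for each cell, whose intervals $J$ are disjoint. These moves are constant on dyadic intervals of length $2\sigma$, and
\begin{equation}\label{eq:gain}
 \min(\rho,m/n)\ll_{s_0}2^{-s/6}.
\end{equation}
\end{lemma}

The corrections made in stage $s$ for block $M$ will be constant on dyadic intervals of length $\sigma$, and will not touch any cell opened in a stage up to $s$ (see Lemma \ref{lem:state}). This is all that the proof needs to know about them.

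\begin{proof}
Use $2L+1$ rounds for the cuts and $4^L$ rounds for each depth $\ell<s$. The cut points involved are multiples of $2^{-2s-1}H_M$, so $s+1$ bisections lead to multiples of $2\sigma$. The sequence $w_0$, the cuts, and the corrections from stages up to $s/2$ are constant on the dyadic intervals of length $2\sigma$ near block $M$. Hence so are the moves.

The bound \eqref{eq:gain} is trivial if $s=s_0$ or $\ell\ge s/2$. The other rounds involve only cells left unopened in stage $s/2$. The $2^{-s/2}M$-neighbourhood of $\cC_M$ has measure $O(2^{-s/6}M)$, because $1-\log2/\log3>1/3$, and its components have length at least $h(M)$. It therefore contains $O(2^{-s/6}n)$ positions.
\end{proof}

\section{Partial colouring estimates}\label{sec:walk}

Write $F_{j,\tau}=I^\tau\nu^j$, and put
\[
 \gamma_j=8^{-j}\alpha,\qquad\delta=\alpha\gamma_r/8.
\]
Let $2\le j\le r$, and let $t\le h(x)$ be a power of two dividing $x\ge1$. A \emph{test} of degree $j$ is the polynomial function
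\[
 \Lambda(\nu)=x^{-e(j,\tau)}\bigl(F_{j,\tau}(x)-F_{j,\tau}(x-t)\bigr).
\]
When $t>h(x)/4$, we also count $x^{-e(j,\tau)}F_{j,\tau}(x)$ as a test. In both cases we put $\phi=t/h(x)$, and $\Lambda'[u]$ denotes the derivative of $\Lambda$ at the current $\nu$ in the direction $u$.

Suppose that $m\ge1$ moves $(u_l,[a_l^-,a_l^+])$ remain in a round of stage $s$ in block $M$. With $n,\sigma$ as in Lemma \ref{lem:rounds}, put $X=2^s(1+n/m)^\eta$. By the choice of $\eta$ and \eqref{eq:gain},
\begin{equation}\label{eq:X}
 2^s\le X\le n^{1/(20pB)},\qquad\rho m/n\ll_{s_0}X^{-1/12}.
\end{equation}
Define
\[
 \psi=\frac1{2\sigma}(1-z^{2\sigma})^r\ind_{[0,2\sigma)},\qquad
 \Psi v=\psi\sum_yv(y)z^{\sigma y},
\]
and give each test with $x\ge M/2$ the weight
\[
 \omega=\omega_\Lambda=\phi^{\gamma_j}(2Xx/M)^{-\delta}\le1.
\]
We consider changes
\[
 U=\sum_{l\le m}a_lu_l+\Psi v,\qquad a_l\in[a_l^-,a_l^+].
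\]
The term $\Psi v$ is the \emph{correction}. Such a change is \emph{good} if the following conditions hold, where $C_0$ is a large constant depending only on $\alpha,r,w,L$.
\begin{itemize}
\item[(G1)] $\|v\|_\infty\le2X^{-5}$, and $v(y)=0$ unless $\sigma y$ is within $2^{-2s}M$ of $\cC_M$.
\item[(G2)] $\|\widehat U\|_p\le C_0\sigma^{-1/p}(\sqrt m+\sqrt n/X)$.
\item[(G3)] Adding $U$ changes each test of degree $j$ with $x\ge M/2$ by at most $3K_j\omega$.
\end{itemize}
A good change is supported in $(M/2,4M)$, so it does not affect the other tests.

\begin{lemma}\label{lem:key}
If all earlier changes were good, then there is a good change in which at least $m/2$ of the $a_l$ are endpoints of their intervals.
\end{lemma}

Each unfinished move keeps its $u_l$, and its interval is translated by $-a_l$. Repeated applications of Lemma \ref{lem:key} therefore complete every round. Before proving the lemma we record what goodness implies. In the next two lemmas, $\nu$ is the sum of the changes from the earlier applications and of any good change for the present one.

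\begin{lemma}\label{lem:state}
The bounds \eqref{eq:f} hold, and the corrections of stage $s$ disturb no cut or cell that is made or opened in a stage up to $s$. There are $C_1\asymp1$ and $C_j\asymp K_j$ $(2\le j\le r)$ such that, for $x,t\ge1$,
\begin{align}
 |F_{j,\tau}(x)|&\le C_jx^{e(j,\tau)},\label{eq:sup}\\
 |F_{j,\tau}(x)-F_{j,\tau}(x-t)|&\le C_jx^{e(j,\tau)}\Bigl(\frac t{h(x)}\Bigr)^{\gamma_j}
 \qquad\bigl((j,\tau)\ne(1,1)\bigr).\label{eq:holder}
\end{align}
Finally, let $x\ge M_0/2$ and $1\le t\ll h(x)$. For any family of disjoint intervals $J$ with $|J|\le t$ and $\mu(J)\gg1$, we have
\begin{equation}\label{eq:pairs}
 \sum_J(\mu+w_0)(x-J^+)\ll x^\alpha\Bigl(\frac t{h(x)}\Bigr)^{\alpha/4},
\end{equation}
where $J^+$ is the $t$-neighbourhood of $J$.
\end{lemma}

\begin{proof}
Within a round, $m\ll n$ and $m$ is at least halved by each application. So for fixed $b>0$, the sum of $X^{-b}$ over all applications in one block is
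\begin{equation}\label{eq:sumX}
 \ll_b\sum_{s\ge s_0}s2^{-bs}.
\end{equation}
By (G1), $\Psi v\ll X^{-2}/h(M)$ and $I^\tau\Psi v\ll X^{-5}\sigma^{\tau-1}$. This gives \eqref{eq:f} when $s_0$ is large. These sequences are supported within $2^{1-2s}M$ of $\cC_M$, whereas the cuts and open cells of the stages up to $s$ are at distance $\gg2^{-s}M$ from $\cC_M$. This proves the first sentence.

For $j=1$, both \eqref{eq:sup} and \eqref{eq:holder} follow from \eqref{eq:linear}. For $j\ge2$, sum (G3) over all applications with $M\le2x$ and use \eqref{eq:sumX}. We obtain $\Lambda(\nu)\ll K_j\phi^{\gamma_j}$ for every test. We may assume that $x\ge M_0$. If $t\le h(x)/2$, then $[x-t,x)$ is a disjoint union of dyadic intervals, at most two of each length, and \eqref{eq:holder} follows by summing a geometric series. To get \eqref{eq:sup}, compare $x$ with the preceding multiple of the power of two in $(h(x)/4,h(x)/2]$. For $t>h(x)/2$, \eqref{eq:holder} follows from \eqref{eq:sup} after enlarging $C_j$.

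Put $J^*=[x-2t,x+2t]$. The left side of \eqref{eq:pairs} is
\[
 \ll\bigl((\mu+w_0)\mu\bigr)(J^*)\le\nu^2(J^*)+3(w_0\mu)(J^*).
\]
As $M_0$ is large, \eqref{eq:sup} gives $\nu^2(J^*)\ll C_2x^{\alpha/2}\le x^{3\alpha/4}$. This is acceptable because $t/h(x)\ge1/x$. By \eqref{eq:linear}, $\mu$ has mass $O(x^\alpha)$ on $[0,x/2]$, and mass $O(1)$ on each interval of length $h(x)$ in $[x/2,2x]$. Also $w_0(J^*-a)\ll t^\alpha$ for all $a$, and $w_0(J^*-a)\ll t(x-a)^{\alpha-1}$ if $x-a\ge4t$. Summing against $\mu(a)$ gives
\[
 (w_0\mu)(J^*)\ll t^\alpha+x^\alpha t/h(x)\ll x^\alpha(t/h(x))^\alpha.
\]
This proves \eqref{eq:pairs}.
\end{proof}

Let $\cY=\{y\in\Z:M/2\le\sigma y\le4M\}$, so that $|\cY|\le X^4n$. In the rest of this section, the exponent in $X^{O(1)}$ depends only on $r$.

\begin{lemma}\label{lem:var}
Let $\Lambda$ be a test of degree $j$ with $x\ge M/2$. Put $g(y)=\Lambda'[z^{\sigma y}\psi]$ for $y\in\cY$, and $g(y)=0$ otherwise. Then
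\begin{gather}
 \sum_{l\le m}\Lambda'[u_l]^2\ll_{s_0}C_{j-1}^2\omega^4,\label{eq:var0}\\
 \|\widehat g\|_{8/3}^2\ll C_{j-1}X^{O(1)}\omega^4.\label{eq:var1}
\end{gather}
\end{lemma}

\begin{proof}
The derivative $\Lambda'[u]$ is obtained by replacing $F_{j,\tau}$ with $jF_{j-1,\tau}u$ in the definition of $\Lambda$. Note that $e(j,\tau)-e(j-1,\tau)=\alpha/2$.

Suppose that $(j,\tau)\ne(2,1)$. The right side of \eqref{eq:holder} is nondecreasing in $x$. We may apply that bound either across the intervals in \eqref{eq:move} or across the shift $t$. This gives
\[
 \Lambda'[u_l]\ll C_{j-1}x^{-\alpha/2}\min(\rho,\phi)^{8\gamma_j}.
\]
If $(j,\tau)=(2,1)$, then $\Lambda'[u_l]\ll x^{-\alpha/2}$ by \eqref{eq:sup}. Put $t'=\rho h(M)$. The sequence $Iu_l$ is bounded and supported on the intervals $J$, and $(1-z^t)Iu_l\ll\min(1,t/t')$. Since $F_{1,1}u_l=\nu\cdot Iu_l$ and $|\nu|\le\mu+w_0$, applying \eqref{eq:pairs} at $x$ and at $x-t$ gives
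\[
 \sum_l|\Lambda'[u_l]|\ll x^{\alpha/2}\min\Bigl(1,\frac t{t'}\Bigr)\Bigl(\frac{t'}{h(x)}\Bigr)^{\alpha/4}
 \ll x^{\alpha/2}\min(\rho,\phi)^{16\gamma_2}.
\]
In both cases, therefore,
\[
 \sum_l\Lambda'[u_l]^2\ll C_{j-1}^2\min(mx^{-\alpha},\rho,\phi)^{16\gamma_j}
 \le C_{j-1}^2\phi^{4\gamma_j}(\rho mx^{-\alpha})^{6\gamma_j}.
\]
By \eqref{eq:X} we have $\rho mx^{-\alpha}\ll_{s_0}(2Xx/M)^{-\alpha/12}$, and \eqref{eq:var0} follows.

Next, $\|\psi\|_1\ll1$ and $\|(1-z^t)\psi\|_1\ll t/\sigma$. Hence \eqref{eq:sup} gives
$g(y)\ll C_{j-1}x^{-\alpha/2}\min(1,t/\sigma)$. As $t/\sigma\ll\phi X^3x/M$, we obtain
\begin{equation}\label{eq:g2}
 \|g\|_2^2\ll C_{j-1}^2X^4(M/x)^\alpha(t/\sigma)^{8\gamma_j}\ll C_{j-1}^2X^{O(1)}\omega^8.
\end{equation}

On $[0,x]$, the sequence $\nu$ agrees with the sum $\nu_x$ of the changes made for blocks $M'\le2x$. Sum (G2) over the applications in a round, then over the rounds of the stages up to $s$, and then over $M'$. Since $\alpha/2>(1-\alpha)/p$, this gives
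\[
 \|\widehat{\nu_x}\|_p\ll Xx^{\alpha/2}h(x)^{-1/p}.
\]
Put $G=\nu_x^{j-1}I^\tau\psi$ and $q=p/(j-1)\ge4$. For any $x'$, the Fourier transform of $y\mapsto G(x'-\sigma y)$ at $\xi$ has modulus at most
\[
 \frac1\sigma\sum_{a\bmod\sigma}\Bigl|\widehat G\Bigl(\frac{\xi+a}\sigma\Bigr)\Bigr|.
\]
Also $\widehat{I^\tau\psi}(\xi)\ll\sigma^\tau(1+\sigma|\xi|)^{-1}$ for $|\xi|\le1/2$. By H\"older's inequality in $a$, the $L^q$ norm of that Fourier transform is
\[
 \ll\sigma^{\tau-1+1/q}\|\widehat{\nu_x}\|_p^{j-1}\ll X^rx^{e(j,\tau)},
\]
because $\sigma\le h(x)$. Taking $x'=x$ and $x'=x-t$, and using the theorem of M.~Riesz, we get $\|\widehat g\|_4\ll X^r$. Now \eqref{eq:var1} follows from \eqref{eq:g2} and $\|\widehat g\|_{8/3}^2\le\|g\|_2\|\widehat g\|_4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Each $u_l$ is balanced and constant on dyadic intervals of length $2\sigma$. Hence $u_l=\Psi\chi_l$, where $\chi_l$ is supported in an interval of length $O(X^3)$ and $\|\chi_l\|_1\le X^{O(1)}$. These intervals have bounded overlap, and so do the supports of the $\chi_l^2$.

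\smallskip
\emph{The walk.} Put $d_i=nX^{-(i+1)/\eta}$, so that $d_0\le m/4$, and let $i_*\ge1$ be least with $d_{i_*}<1$. Let $\varepsilon>0$ be very small, and write $O_*$ for bounds that may depend on everything except $\varepsilon$. We start from $U=0$. Each step adds
\[
 \varepsilon\Psi(v_0+v_1+\dots+v_{i_*})
\]
to $U$ and to $\nu$. Given the past, the $v_i$ will be independent, with mean zero and size $O_*(1)$. We call $i$ the level of $v_i$. Level $0$ changes the $a_l$, and the other levels make up the correction. Since $\nu$ is balanced and supported in $[0,4M_*]$, only finitely many tests can be nonzero.

Let $Z_{i,\Lambda}$ be the sum of $\varepsilon\Lambda'[\Psi v_i]$ over the steps so far, each derivative being taken just before its step. For $i\ge1$ and $y\in\cY$, let $Z_{i,y}$ be the sum of $\varepsilon v_i(y)$. The linear form $v\mapsto\Lambda'[\Psi v]$ is \emph{tight} at level $i$ if $|Z_{i,\Lambda}|\ge2^{-i}K_j\omega$. The form $v\mapsto v(y)$ is tight at level $i\ge1$ if $|Z_{i,y}|\ge2^{-i}X^{-5}$. A coefficient $a_l$ is \emph{frozen} if it is within $\sqrt\varepsilon$ of an endpoint. Frozen coefficients will not move, and all forms tight at level $i$ will vanish on $v_i$.

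The walk stops as soon as one of the following occurs.
\begin{itemize}
\item[(a)] At least $m/2$ coefficients are frozen.
\item[(b)] The number of steps reaches $16\varepsilon^{-2}$.
\item[(c)] For some $i$, more than $d_i$ forms are tight at level $i$.
\item[(d)] $\|\widehat U\|_p$ exceeds half the bound in (G2).
\item[(e)] The total change of some test $\Lambda$ differs from $\sum_iZ_{i,\Lambda}$ by more than $\omega/2$.
\end{itemize}
The support condition in (G1) is checked below. The other conditions hold up to and including the stopping time, and they survive a further change $O_*(\sqrt\varepsilon)$ of the $a_l$. Thus Lemmas \ref{lem:state} and \ref{lem:var} apply at every step. It suffices to prove that (a) has positive probability, since we may then move the frozen coefficients to their endpoints.

\smallskip
\emph{Choice of the $v_i$.} Let $T$ be a real matrix and $\zeta$ a vector of independent uniform signs. Let $\Pi$ be the orthogonal projection whose kernel consists of the vectors $\xi$ such that all forms tight at level $i$ vanish on $T\xi$. To \emph{split $T$ at level $i$} is to put
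\[
 v_i=T(1-\Pi)\zeta,\qquad\tilde v_i=T\Pi\zeta.
\]
The tight forms vanish on $v_i$, the matrix $\Cov\tilde v_i$ has rank at most $d_i$, and
\begin{equation}\label{eq:split}
 \Cov v_i+\Cov\tilde v_i=TT^{\mathsf T}.
\end{equation}
Only the distribution of $\tilde v_i$ will be used, and different levels use independent signs. For a random sequence $v$ of mean zero, both $\E v^2$ and $\E|\widehat v|^2$ are linear functions of $\Cov v$.

At level $0$, split the matrix whose columns are the $\chi_l$ with $a_l$ not frozen. The vector of these $a_l$ then moves by $\varepsilon(1-\Pi)\zeta$. If $D$ is the sum of the corresponding $\chi_l^2$, then $\E v_0^2=D-\E\tilde v_0^2$. This is the drift to be cancelled.

Put $\lambda^2=n^{1-1/(4p)}$. Consider the random pair $(v',v'')$ that equals
\[
 \sqrt2\,(\tilde v_0,\tilde v_0)\qquad\text{or}\qquad
 \sqrt2\,(-\lambda^{-1}z^{-M/\sigma}D,\ \lambda z^{M/\sigma}),
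\]
each with probability $1/2$. Then $\E v'v''=-\E v_0^2$. The function $\E|\widehat{\tilde v_0}|^2$ is at most $X^{O(1)}n$ by \eqref{eq:split}. Its integral is $\tr\Cov\tilde v_0\le X^{O(1)}d_0$, since the matrix we split has operator norm $X^{O(1)}$. Moreover, $\|\widehat D\|_\infty$ and $\|\widehat D\|_2^2$ are at most $X^{O(1)}n$. So the spectrum $S$ of the pair satisfies
\begin{equation}\label{eq:S0}
 \|S\|_{2p}\le X^{O(1)}n\bigl((d_0/n)^{1/(2p)}+n^{-1/(4p)}\bigr)\le X^{O(1)-5B}n.
\end{equation}

We now move this pair close to the Cantor set. Both members are supported in $\cY$. Break them into pieces by pointwise multiplication with the tent functions $\max(0,1-|y/\lceil n\rceil-a|)$, $a\in\Z$. These form a partition of unity, and their Fourier transforms have $L^1$ norm $1$. There are $Q\le X^8$ pairs of tents meeting $\cY$. Choose one such pair uniformly, and multiply the two corresponding pieces by $\sqrt Q$. If either piece vanishes, replace both by zero.

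Otherwise take $y',y''$ in the supports of the two pieces. Then $\sigma(y'+y'')$ is within $O(h(M))$ of $[2M,4M]$. By \eqref{eq:cantor}, we can translate the pieces by opposite integers so that both lie within $O(n)$ of $\sigma^{-1}\cC_M$. This does not change their product. The new pair therefore still has $\E v'v''=-\E v_0^2$. By the Cauchy--Schwarz and Young inequalities, its spectrum $S_1$ satisfies
\begin{equation}\label{eq:S1}
 \|S_1\|_{2p}\le Q\|S\|_{2p}\le X^{-4B}n,
\end{equation}
where we used \eqref{eq:S0} and took $B$ large. Call this the first pair.

For $i=1,\dots,i_*$ in turn, apply Lemma \ref{lem:shift} to the $i$th pair with $P=P_i=\lceil2^{-i}n\rceil$, obtaining $b_i$ and $E_i$. Split $(\Cov b_i)^{1/2}$ at level $i$, and take $(\tilde v_i,\tilde v_i)$ as the next pair, with spectrum $S_{i+1}$. The shifts add up to at most $n$. So every $v_i$ with $i\ge1$ is supported within $O(n)$ of $\sigma^{-1}\cC_M$. As $n\sigma\le2^{-3s}M$, the support condition in (G1) holds. Since $d_{i_*}<1$, we have $\tilde v_{i_*}=0$, and \eqref{eq:split} telescopes to
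\begin{equation}\label{eq:cancel}
 \E(v_0+\dots+v_{i_*})^2=E_1+\dots+E_{i_*}=:E.
\end{equation}

\smallskip
\emph{Size of the $v_i$.} We claim that
\begin{equation}\label{eq:Si}
 \|S_i\|_p/P_i\le X^{-Bi}\qquad(1\le i\le i_*).
\end{equation}
For $i=1$ this follows from \eqref{eq:S1}. We have $S_{i+1}\le2\E|\widehat{b_i}|^2\le2S_i$, so $\|S_i\|_{2p}\le2^in$. By \eqref{eq:toep} and \eqref{eq:split}, $\Cov\tilde v_i$ is dominated by the Toeplitz matrix on $\cY$ with symbol $S_i/P_i$. Its Hilbert--Schmidt norm is therefore at most $|\cY|^{1/2}\|S_i\|_2/P_i$. Its rank is at most $d_i$, so
\[
 \|S_{i+1}\|_1=2\tr\Cov\tilde v_i\le2\cdot4^i(d_i|\cY|)^{1/2}\le X^{-4pB(i+1)}n.
\]
Interpolating between $L^1$ and $L^{2p}$ gives $\|S_i\|_p\le2^iX^{-2Bi}n$ for $i\ge2$. This proves \eqref{eq:Si}.

Since $p\ge4$, it follows from \eqref{eq:toep}, \eqref{eq:Si} and H\"older's inequality that
\[
 \E\langle v_i,g\rangle^2\le X^{-Bi}\|\widehat g\|_{8/3}^2\qquad(i\ge1)
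\]
for every $g$. For large $B$, this and Lemma \ref{lem:var} give
\begin{equation}\label{eq:variances}
 \E v_i(y)^2\le X^{-Bi}\quad(i\ge1),\qquad
 \E\Lambda'[\Psi v_i]^2\ll_{s_0}C_{j-1}^2X^{-2i}\omega^4\quad(i\ge0).
\end{equation}

\smallskip
\emph{Event} (b). Each step increases $\sum a_l^2$ in conditional mean by at least $\varepsilon^2(m/2-d_0)\ge\varepsilon^2m/4$, and $\sum a_l^2\le m$ always. So the expected number of steps is at most $4\varepsilon^{-2}$, and (b) has probability at most $1/4$.

\smallskip
\emph{Event} (c). By Lemma \ref{lem:azuma} and \eqref{eq:variances}, a given coordinate form becomes tight at level $i\ge1$ with probability at most $2\exp(-X^i)$. As $s_0$ is large, the expected number of such forms is at most $2^{-i-6}d_i$. A given test becomes tight at level $i\ge0$ with probability at most
\[
 2\exp\bigl(-c_1(K_j/C_{j-1})^2X^i\omega^{-2}\bigr),
\]
where $c_1\gg_{s_0}1$. There are $O(2^aN^\alpha)$ tests with $x\asymp N$ and $\phi\asymp2^{-a}$. Hence $\sum_\Lambda\omega^q\ll_qnX^{-\delta q}$ for $q\ge2/\delta$. Take $q=2/(\delta\eta)$. The last displayed probability is
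$\ll_{s_0}(C_{j-1}/K_j)^{2q}X^{-iq}\omega^q$.
If each $K_j$ is large compared with $C_{j-1}$, the expected number of tests that become tight at level $i$ is thus at most $2^{-i-6}d_i$. By Markov's inequality, (c) has probability at most $1/16$.

\smallskip
\emph{Event} (d). We have $\|\widehat{u_l}\|_p^p\le\|u_l\|_1^{p-2}\|u_l\|_2^2\ll1/\sigma$. Also $\widehat\psi(\xi)\ll(1+\sigma|\xi|)^{-1}$ for $|\xi|\le1/2$, so $\|\widehat{\Psi v}\|_p\ll\sigma^{-1/p}\|\widehat v\|_p$. By Khintchine's inequality, \eqref{eq:split} and \eqref{eq:Si},
\[
 \bigl(\E\|\widehat{\Psi v_i}\|_p^p\bigr)^{1/p}\ll\sigma^{-1/p}\times
 \begin{cases}\sqrt m,&i=0,\\ \sqrt n\,X^{-Bi/2},&i\ge1.\end{cases}
\]
Apply Burkholder's inequality to $\widehat U(\xi)$ and integrate over $\xi$. The expected maximum of $\|\widehat U\|_p^p$ during the walk is $\ll\sigma^{-1}(\sqrt m+\sqrt n/X)^p$. So (d) has probability at most $1/4$ when $C_0$ is large.

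\smallskip
\emph{Event} (e). Expand the change of $\Lambda$ in one step in powers of $\varepsilon$. The linear terms add up to $\sum_iZ_{i,\Lambda}$. By \eqref{eq:cancel}, the conditional mean of the quadratic term is obtained by replacing $F_{j,\tau}$ with $\varepsilon^2\binom j2I^\tau\nu^{j-2}G$ in the definition of $\Lambda$, where
\[
 G=\psi\,\Psi E=\frac\psi{1-z^{2\sigma}}\,\Psi\bigl((1-z^2)E\bigr).
\]
Lemma \ref{lem:shift} and \eqref{eq:Si} give $\|(1-z^2)E\|_2\le1$. Since $\|\psi/(1-z^{2\sigma})\|_1\ll1$, we get
\[
 \|G\|_1\ll X^2\sqrt n,\qquad\|I^\tau G\|_\infty\ll\sigma^{\tau-1}.
\]
Use the first bound with \eqref{eq:sup} if $j\ge3$, and the second if $j=2$. The moduli of the conditional means then add up to $O(C_rx^{-\alpha/4})$. This is less than $\omega/4$, because $\omega\ge x^{-\alpha/8}$ and $x\ge M_0$.

The centred quadratic terms form a martingale with variance $O_*(\varepsilon^2)$, and the higher terms add up to $O_*(\varepsilon)$. By Doob's inequality, the probability of (e) tends to $0$ with $\varepsilon$. Hence (a) has positive probability, and the lemma follows.
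\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:sim}}\label{sec:proof}

From now on implied constants may depend on all parameters except $M_*$. After the last stage, so little rounding remains that it can be done at random.

\begin{lemma}\label{lem:finish}
There is a set $A\subseteq\N$ such that
\[
 \bigl(I^\tau(\ind_A-w_0)^j\bigr)(x)\ll x^{e(j,\tau)}\qquad(1\le x\le M_*)
\]
for all integers $1\le j,\tau\le r$.
\end{lemma}

\begin{proof}
Carry out all stages by Lemma \ref{lem:key}, and let $\mu$ be the result. Call the open cells \emph{ordinary} and the others \emph{exceptional}. The last stage in a block $2M_0\le M\le M_*$ has $M^{\eta/2}<2^s\le M^\eta$. So, for $N\le M_*$, the carriers meeting $[0,N]$ have length $O(h(N)N^{-\eta/2})$. As in Lemma \ref{lem:rounds}, only $O(N^{\alpha-\eta/12})$ exceptional cells meet $[0,N]$.

We apply the following random steps, in a fixed order, to the cells with position $x\le3M_*/2$. Each step has conditional mean zero.
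\begin{itemize}
\item[(i)] Make each missing cut, with mesh $\asymp h(x)x^{-2\eta}$.
\item[(ii)] Refine each cell to depth $\lceil\eta\log_2x\rceil$. This counts as one step for each cell.
\item[(iii)] From left to right, apply Lemma \ref{lem:local} to each group and its successor, with point masses as states.
\end{itemize}
All bisections fall at integers because $3\eta<1-\alpha$. The atoms lie in disjoint intervals, so on $[0,M_*]$ the outcome is the indicator of a set $A$.

Denote the steps by $u_1,u_2,\dots$. There are $O(1)$ of them for each cell. Each is balanced, has $\|u_i\|_1\ll1$, and is supported within $O(h(x))$ of the position of its cell. Attach to each step $O(1)$ fixed disjoint intervals $J$ that cover its support and satisfy $u_i(J)=0$. If the step involves only ordinary cells, take the carriers of $\mu$ in these cells, and call them ordinary. Otherwise take one interval of length $O(h(x))$, and call it exceptional. Let $\cJ$ be the list of all attached intervals.

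Put $F^{(i)}_{j,\tau}=I^\tau(\mu-w_0+u_1+\dots+u_i)^j$. For a family $F=(F^{(i)})_{i\ge0}$ of sequences on $\N$, define
\begin{align*}
 \|F\|_{(N)}&=\max_{x\le N}\max_i|F^{(i)}(x)|,\\
 [F]_{(N)}&=N^{-\alpha}\max_{x\le N}\sum_{J\in\cJ}\max_i\osc(F^{(i)};x-J),
\end{align*}
where $\osc$ denotes the maximum minus the minimum. Only $O(N^\alpha)$ intervals contribute, so $[F]_{(N)}\ll\|F\|_{(N)}$. We prove by induction on $j$ that, with probability at least $1-j/(2r)$, the bounds
\begin{equation}\label{eq:ind}
 \|F_{j,\tau}\|_{(N)}\ll N^{e(j,\tau)},\qquad[F_{j,\tau}]_{(N)}\ll N^{e(j,\tau)-\eta_j}
\end{equation}
hold for all $\tau$, all $N\le M_*$ and all degrees up to $j$. Here the $\eta_j$ are positive constants. The first bound implies the lemma.

Let $j=1$. The first bound follows from \eqref{eq:bal} and \eqref{eq:linear}. It shows that the exceptional intervals contribute acceptably to the second. If $\tau\ge2$, so do the ordinary ones, since $(1-z)F_{1,\tau}=F_{1,\tau-1}$.

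For $\tau=1$, each oscillation is $O(1)$, and it suffices to bound the sum at a large $x$ by $O(x^{\alpha-\eta_1})$. Discard the $O(x^{\alpha-\alpha\eta/24})$ intervals that meet $[0,x^{1-\eta/24}]$. An exceptional cell meets $x-J$ for $O(x^{\eta/24})$ of the remaining $J$, so we may discard all such $J$ as well. Ordinary atoms never leave their carriers. For the intervals that are left, we therefore have
\[
 \max_i\osc(F^{(i)}_{1,1};x-J)\le(\mu+w_0)(x-J^+),
\]
where $J^+$ is the $t$-neighbourhood of $J$ for a suitable $t\asymp h(x)x^{-\eta/2}$. Each carrier occurs $O(1)$ times in $\cJ$, so \eqref{eq:pairs} completes the case $j=1$.

For $j\ge2$, write $F^{(i)}_{0,\tau}=I^\tau$ and expand
\[
 F^{(i)}_{j,\tau}=F^{(0)}_{j,\tau}+\sum_{l=1}^j\binom jl\sum_{a\le i}F^{(a-1)}_{j-l,\tau}u_a^l.
\]
The first term satisfies \eqref{eq:ind} by \eqref{eq:sup} and \eqref{eq:holder}. The supports of the $u_a^j$ have bounded overlap, so the term $l=j$ is $O(h(N)^{\tau-1})$ on $[0,N]$ by \eqref{eq:bal}. For $2\le l<j$, only $O(N^\alpha)$ steps contribute. By the triangle inequality, each of the two seminorms of this term is $O(N^\alpha)$ times the same seminorm of $F_{j-l,\tau}$. This suffices, since $\alpha+e(j-l,\tau)\le e(j,\tau)$.

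The term $l=1$, evaluated at $x$, is a martingale. Its $a$th increment is bounded by a predictable quantity
$c_a\ll\sum_J\osc(F^{(a-1)}_{j-1,\tau};x-J)$,
where $J$ runs over the intervals attached to step $a$. When \eqref{eq:ind} holds for $j-1$, we have
\[
 \sum_ac_a^2\ll x^\alpha\|F_{j-1,\tau}\|_{(x)}[F_{j-1,\tau}]_{(x)}\ll x^{2e(j,\tau)-\eta_{j-1}}.
\]
Apply Lemma \ref{lem:azuma} with the threshold $Cx^{e(j,\tau)-\eta_{j-1}/4}$. For large $C$, the failure probabilities summed over $x$ and $\tau$ are less than $1/(2r)$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:round}]
The constants in Lemma \ref{lem:finish} do not depend on $M_*$, and the estimate at $x$ involves only $A\cap[0,x]$. By compactness of $\{0,1\}^\N$, one set $A$ satisfies that estimate for all $x$.

Write $\ind_A-w=\nu+\nu_0$ with $\nu=\ind_A-w_0$. By Lemma \ref{lem:start}, for $x\ge2$ and $0\le l<j$,
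\[
 (I^\tau\nu^{j-l}\nu_0^l)(x)\ll x^{e(j-l,\tau)}(\log x)^l,\qquad
 (I^\tau\nu_0^j)(x)\ll x^{e(1,\tau)}(\log x)^{j-1}.
\]
This proves the proposition for integer $\tau$.

Finally, let $F=I^\tau(\ind_A-w)^j$ with an integer $1\le\tau<r$, and let $0<\gamma<1$. The coefficients of $I^\gamma$ are positive, decreasing and $O((y+1)^{\gamma-1})$. In $(I^\gamma F)(x)$, estimate the terms with $y\le h(x)$ directly, and the others by partial summation and the bound for $IF$. Both parts are $O(x^{e(j,\tau)}h(x)^\gamma)$, as required.
\end{proof}

The two theorems are special cases of the following statement.

\begin{proposition}\label{prop:final}
Let $w=I^\alpha Q$, where $Q$ is a real polynomial in $z$ that is positive at $z=1$, and let $K\ge2$. Put $\Theta=\theta(k,\alpha)+(\tau-1)(1-\alpha)$. There is a set $A\subseteq\N$ with
\[
 R^\tau_{k,A}(N)=(I^\tau w^k)(N)+O(N^\Theta)\qquad(2\le k\le K,\ 1\le\tau\le K).
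\]
For no $A$, $k$ and $\tau$ is the error $o(N^\Theta)$.
\end{proposition}

\begin{proof}
The sequence $w$ satisfies \eqref{eq:w}. Take $A$ from Proposition \ref{prop:round} with $r\ge2K$. Then
\[
 I^\tau(\ind_A^k-w^k)=\sum_{j=1}^k\binom kjQ^{k-j}I^{\tau+(k-j)\alpha}(\ind_A-w)^j.
\]
The upper bound follows, because
\[
 e\bigl(j,\tau+(k-j)\alpha\bigr)=\frac{(j-1)\alpha}2+(k-j)\alpha(1-\alpha)+(\tau-1)(1-\alpha)\le\Theta.
\]

For the lower bound we follow \cite{Yan}. Suppose that $E=I^\tau(\ind_A^k-w^k)$ satisfies $E(N)=o(N^\Theta)$. Let $\Phi(\zeta)$, $W(\zeta)$ and $\Delta(\zeta)$ be the generating functions of $\ind_A$, $w$ and $(1-z)^\tau E$, evaluated at $z=e^{-\zeta}$. Thus
\[
 \Phi^k=W^k+\Delta.
\]
Fix a large constant $b$, let $N\to\infty$, and put $T=bN^{\alpha-1}$. Below, the implied constants are independent of $b$, although the $o$-terms may depend on it.

Since $\Theta+1-\tau<k\alpha$, we have $\Phi(\zeta)\sim W(\zeta)\sim\kappa_0\zeta^{-\alpha}$ as $\zeta\downarrow0$, for some $\kappa_0>0$. Now put $\zeta=1/N+it$. The positivity of the Fej\'er kernel and the strict convexity of $x^{-\alpha}$ give
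\begin{equation}\label{eq:fejer}
\begin{split}
 \int_{-T}^T|\Phi'(\zeta)|^2\,dt&\ge T\sum_{a\in A}a^2e^{-2a/N}\\
 &\ge TN^2\bigl(\Phi(2/N)-2\Phi(3/N)+\Phi(4/N)\bigr)\gg bN^{2\alpha+1}.
\end{split}
\end{equation}

Let $\Delta^*(t)$ be the maximum of $|\Delta|$ on the disc of radius $1/(4N)$ about $\zeta$. The mean value inequality and Parseval's identity give
\begin{equation}\label{eq:Delta}
 \int_{-T}^T\Delta^*(t)^2\,dt\ll T^{2\tau}\sum_xE(x)^2e^{-x/N}=o(N^{2\theta+2\alpha-1}).
\end{equation}
On this disc, $|W|\asymp|\zeta|^{-\alpha}$ and $W'\ll|\zeta|^{-\alpha-1}$. If $\Delta^*|\zeta|^{k\alpha}$ is smaller than a suitable constant, then throughout the disc $\Phi$ equals a fixed $k$th root of unity times $W$, up to $O(\Delta^*|\zeta|^{(k-1)\alpha})$. Otherwise $\Phi\ll(\Delta^*)^{1/k}$ there. In either case Cauchy's estimate gives
\[
 \Phi'(\zeta)\ll|\zeta|^{-\alpha-1}+NY(t),\qquad
 Y=\min\bigl(\Delta^*|\zeta|^{(k-1)\alpha},(\Delta^*)^{1/k}\bigr).
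\]
If $\alpha\le1/2$, use the first entry of the minimum. If $\alpha>1/2$, use the second entry and H\"older's inequality. In both cases \eqref{eq:Delta} gives $\int_{-T}^TY^2=o(N^{2\alpha-1})$. Hence
\[
 \int_{-T}^T|\Phi'(\zeta)|^2\,dt\ll N^{2\alpha+1}
\]
for large $N$. This contradicts \eqref{eq:fejer} when $b$ is large.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:sim}]
Theorem \ref{thm:sim} is Proposition \ref{prop:final} with $Q=\kappa$.

For Theorem \ref{thm:main}, note that the $N$th coefficient of $I^{\beta+1-i}$ has an asymptotic expansion in the powers $N^{\beta-i},N^{\beta-i-1},\dots$. For integers $0\le i<\beta$ its leading coefficient is $1/\Gamma(\beta+1-i)\ne0$, and for $i\ge\beta$ the $N$th coefficient is $O(1)$. So there is a real polynomial $P$, with value $c\Gamma(\beta+1)>0$ at $z=1$, such that
\[
 (I^{\beta+1}P)(N)=cN^\beta+O(1).
\]
Let $Q$ be the Taylor polynomial of degree $k-1$ of $P^{1/k}$ at $z=1$. Then $Q^k-P$ is divisible by $(1-z)^k$, so $w=I^\alpha Q$ satisfies $(Iw^k)(N)=cN^\beta+O(1)$. Both assertions now follow from Proposition \ref{prop:final} with $\tau=1$.
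\end{proof}

\end{document}
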